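\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\ct}{ct}
\newcommand{\Ric}{\mathbf{Ric}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title{Splitting theorems for hypersurfaces in spacetimes of Lipschitz and lower regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Graf showed that in a smooth globally hyperbolic spacetime, under suitable bounds on the timelike Ricci curvature and on the mean curvature of a hypersurface $\Sigma$, a single $\Sigma$-ray of maximal length forces $I^+(\Sigma)$ to be a warped product. We prove this for all locally Lipschitz metrics, with the Ricci bound understood in distributions and $\Sigma$ only a topological hypersurface. More generally, the metric may be H\"older continuous with square integrable first derivatives, provided its maximizers of positive length are timelike. We verify this condition when the time derivative of the metric lies in $L^1_tL^\infty_x$.

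The method also gives the Lorentzian splitting theorem for timelike lines in this class, where it was known for $C^1$ metrics. The main tool is an elliptic regularization of distance functions that replaces the Riccati equation.
\end{abstract}
\maketitle

\section{Introduction}

A comparison theorem bounds a geometric quantity by its value in a model space, and a rigidity theorem describes the case of equality. For Ricci curvature, basic Riemannian examples are the splitting theorem of Cheeger and Gromoll \cite{CG71} and its counterparts for manifolds with boundary \cite{Kas83}. The corresponding hypothesis on an $n$-dimensional spacetime is
\begin{equation}\label{ric}
\Ric(v,v)\ge-(n-1)\kappa\,g(v,v)\quad\text{for all timelike }v .
\end{equation}
Spacetimes with $\kappa=0$ that contain a complete timelike line split by the work of Eschenburg, Galloway and Newman \cite{Esc88,Gal89b,New90}. The case $\kappa>0$ is treated in \cite{AGH98}.

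Suppose that a spacelike hypersurface $\Sigma$ has mean curvature at most $\beta$. Let $f=f_{\kappa,\beta}$ solve
\begin{equation}\label{model}
f''+\kappa f=0,\qquad f(0)=1,\qquad f'(0)=\beta/(n-1),
\end{equation}
and let $b=b_{\kappa,\beta}\in(0,\infty]$ be its first positive zero. Hawking's theorem, in the form given in \cite{TG13}, bounds the time separation from $\Sigma$ by $b$. Extending Galloway's result for $\kappa=\beta=0$ \cite{Gal89a}, Graf described the case of equality.

\begin{thm*}[{Graf \cite[Thm.~5.12]{Gra16}}]
Let $(M,g)$ be smooth and globally hyperbolic and satisfy \eqref{ric}. Let $\Sigma$ be a smooth, connected, spacelike, acausal, future causally complete hypersurface with $H_\Sigma\le\beta$, where
\begin{equation}\label{range}
\kappa>0\quad\text{or}\quad\beta\le-(n-1)\sqrt{|\kappa|}.
\end{equation}
If there is a $\Sigma$-ray of length $b$, then $I^+(\Sigma)\cong(0,b)\times_f(\Sigma,g|_\Sigma)$.
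\end{thm*}

The range \eqref{range} cannot be enlarged \cite[Ex.~4.4]{Gra16}. For smooth metrics and $\kappa=\beta=0$, Galloway and Vega \cite{GV14} allow $C^0$ hypersurfaces, and Minguzzi \cite{Min26} has given a localized version.

Thin shells, matched spacetimes and impulsive waves have metrics that are only Lipschitz, and the Ricci tensor is defined as a distribution for all $g\in C^0\cap W^{1,2}_\loc$ \cite{GT87}. Hawking's inequality is known for Lipschitz metrics \cite{CGH25}, and for $W^{1,p}$ metrics with Riemann tensor in $L^p$, $p>2n$ \cite{KRSV26}. Rigidity has required more regularity. Braun, Gigli, McCann, Ohanyan and S\"amann \cite{BGM25} proved the splitting theorem for lines when $g\in C^1$, also with weights. Braun and S\'alamo Candal \cite{BS26} proved d'Alembert comparison for the distance from a point when $g$ is Lipschitz. They obtain comparison for hypersurfaces under a nonbranching assumption, and leave the Lipschitz splitting theorem for future work. We know of no version of Graf's theorem even for $C^1$ metrics. We prove the following.

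\begin{thm*}
Let $(M,g)$ be globally hyperbolic, and assume one of the following:
\begin{enumerate}
\item[(a)] $g$ is locally Lipschitz;
\item[(b)] $g\in C^{0,\alpha}_\loc\cap W^{1,2}_\loc$ for some $\alpha>0$, and near each point $\partial_tg\in L^1_tL^\infty_x$ in a chart in which $\partial_t$ and $dt$ are timelike;
\item[(c)] $g\in C^{0,\alpha}_\loc\cap W^{1,2}_\loc$ for some $\alpha>0$, and $g$ has timelike maximizers (Definition~\ref{def:tm}).
\end{enumerate}
Suppose that \eqref{ric} holds in distributions.
\begin{enumerate}
\item Let $\Sigma$ be a closed, connected, acausal, future causally complete topological hypersurface with $H_\Sigma\le\beta$ in the support sense (Definition~\ref{def:H}), and assume \eqref{range}. If there is a $\Sigma$-ray of length $b$, then $\Sigma$ is a complete spacelike $C^1$ hypersurface and $I^+(\Sigma)\cong(0,b)\times_f(\Sigma,g|_\Sigma)$.
\item If $\kappa=0$ and $M$ contains a complete timelike line, then $M$ is isometric to the product of $(\R,-dt^2)$ with a complete Riemannian manifold.
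\end{enumerate}
\end{thm*}

Here (a)$\Rightarrow$(b)$\Rightarrow$(c). The precise statements, including the regularity of the isometries, are Theorems~\ref{thm:main} and~\ref{thm:line}. No nonbranching is assumed, and the Sobolev exponent $2$ is the one needed to define the curvature. One would like the theorem for every $g\in C^0\cap W^{1,2}_\loc$, and we do not reach this. H\"older continuity is used for $C^1$ estimates. Below Lipschitz regularity causality theory can degenerate \cite{CG12}, and we do not know whether \eqref{ric} by itself forces maximizers to be timelike.

In our class there is no geodesic equation, and mollifying $g$ produces curvature errors that are only small in $L^1$. We therefore keep $g$ and regularize the distance function $u$, by applying to it a resolvent of the $p$-d'Alembertian. The ellipticity of this operator was observed in \cite{BBC24} and used for splitting in \cite{BGM24,BGM25}. A weak Bochner inequality shows that the regularization $v_\lambda$ satisfies $|dv_\lambda|_g\ge1$ up to an exponentially small error. Hence $\lambda(u-v_\lambda)$, which measures the excess of mean curvature over the model, almost decreases along maximizers. Related Riemannian ideas are the gradient estimates of Bakry--\'Emery theory \cite{AGS15}, their use for $C^0\cap W^{1,2}$ metrics in \cite{MR24}, and the heat flow regularization of distance functions in \cite{CN12}.

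Section~\ref{sec:def} contains the definitions and the facts about maximizers that we need. Section~\ref{sec:comp} proves the comparison theorems, and Section~\ref{sec:eq} treats equality in them. The two parts of the theorem are proved in Sections~\ref{sec:ray} and~\ref{sec:line}.

\subsection*{Notation}
Throughout, $M$ is a connected smooth manifold of dimension $n=m+1\ge2$. The metric $g\in C^{0,\alpha}_\loc\cap W^{1,2}_\loc$, $0<\alpha<1$, has signature $(-,+,\dots,+)$ and is time oriented and globally hyperbolic. We write $|\cdot|_g$ for the Lorentzian norm of a causal vector or covector, and $|\cdot|$ for the Euclidean norm in a chart. Integrals and divergences refer to the volume of $g$, and differential inequalities are meant in distributions. For a function $v$ with $-\nabla v$ future timelike we put
\[
N_v=1/|dv|_g,\qquad \nu_v=-N_v\nabla v .
\]
Thus $\dv\nu_v$ is the mean curvature of the level sets of $v$. The constants $c,C>0$ may change from line to line.

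\section{Definitions}\label{sec:def}

Causal curves are locally Lipschitz and future directed. We write $L$ for Lorentzian length and $\tau$ for the time separation. Global hyperbolicity means that no compact set contains a future or past inextendible causal curve and that all sets $J^+(x)\cap J^-(y)$ are compact. We use the following consequences for continuous metrics \cite{Sam16}. The spacetime is strongly causal, the relation $\le$ is closed, and $J^+(K)\cap J^-(K')$ is compact for compact $K,K'$. The limit curve theorem holds, and $L$ is upper semicontinuous. The function $\tau$ is finite and upper semicontinuous, and causally related points are joined by a maximizer.

\begin{defn}[Timelike maximizers]\label{def:tm}
We say that $g$ \emph{has timelike maximizers} if every maximizer $\sigma$ of positive length between two points satisfies $|\dot\sigma|_g\ge c|\dot\sigma|$ a.e., for some $c=c(\sigma)>0$.
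\end{defn}

Lipschitz metrics have this property \cite{GL18,LLS21}. The next lemma shows that only regularity in time matters, and gives (b)$\Rightarrow$(c).

\begin{lem}\label{lem:time}
Suppose that each point has a chart $(t,x)$ in which $\partial_t$ and $dt$ are timelike and
\[
|g_{ij}(t,x)-g_{ij}(s,x)|\le|k(t)-k(s)|
\]
for some continuous nondecreasing function $k$. Then $g$ has timelike maximizers.
\end{lem}

\begin{proof}
Let $\sigma(t)=(t,x(t))$ be a maximizer on a short interval $I$, and put $\ell=|\dot\sigma|_g$. Suppose that $I_0=\{\ell\ge\ell_0\}$ and $I_1=\{\ell\le\ell_1\}$ have positive measure, where $0<\ell_1<\ell_0$. Put $k_\delta(t)=k(t+\delta)-k(t-\delta)$. Given $C_0$, we have $C_0\int_Ik_\delta\le\delta/2$ for small $\delta$ if $I$ is short enough. So there is $c'\in[\frac12,1]$ such that
\[
\dot\eta=C_0k_\delta+\frac{\delta}{2|I_1|}1_{I_1}-\frac{c'\delta}{|I_0|}1_{I_0}
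\]
defines a function $\eta$ vanishing at both ends of $I$. It satisfies $|\eta|\le\delta$, and $\dot\eta\to0$ uniformly as $\delta\to0$.

Let $\tilde\sigma(t)=(t+\eta(t),x(t))$. Moving the base point changes the squared speed by at most $Ck_\delta$. Adding $\dot\eta\,\partial_t$ to the velocity changes it by $\dot\eta$ times a factor in a fixed interval $[c_1,C_1]\subset(0,\infty)$. With $C_0=C/c_1$ we get
\[
-g(\dot{\tilde\sigma},\dot{\tilde\sigma})\ge\ell^2+\frac{c_1\delta}{2|I_1|}1_{I_1}-\frac{C_1\delta}{|I_0|}1_{I_0}.
\]
Thus $\tilde\sigma$ is causal and
\[
0\ge L(\tilde\sigma)-L(\sigma)\ge\delta\Big(\frac{c_1}{4\ell_1}-\frac{C_1}{2\ell_0}\Big)+o(\delta).
\]
Hence $\operatorname{ess\,inf}_I\ell\ge c\operatorname{ess\,sup}_I\ell$. Now cover a maximizer by finitely many overlapping short intervals.
\end{proof}

The following is a Lorentzian version of the regularity of geodesics of H\"older metrics, cf.\ \cite{LY06}.

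\begin{lem}\label{lem:short}
Fix a small convex chart $(t,x)$ with $dt$ timelike, and parametrize causal curves by $t$. For each $\theta>0$ there are $r_0,C>0$ such that every maximizer $\sigma$ on an interval of length $r\le r_0$ with $L(\sigma)\ge\theta r$ satisfies $|\dot\sigma|_g\ge\theta/4$ and $[\dot\sigma]_{C^{0,\alpha/2}}\le C$.
\end{lem}

\begin{proof}
For a subinterval $I$, let $w_I$ be the mean of $\dot\sigma$ over $I$. Let $\hat g$ be the constant metric obtained by freezing $g$ at a point of $\sigma(I)$ and subtracting $C|I|^\alpha dt^2$, with $C$ so large that $|\dot\sigma|_g\le|\dot\sigma|_{\hat g}$ on $I$. On $\{dt(w)=1\}$ the function $|w|_{\hat g}$ is uniformly concave.

Call $I$ good if $|w_I|_{g_0}\ge\theta/2$, where $g_0$ is $g$ at the initial point of $\sigma$. If $I$ is good and $r_0$ is small, comparison with the chord gives
\[
|I|\,|w_I|_{\hat g}-c\int_I|\dot\sigma-w_I|^2\ \ge\ L(\sigma|_I)\ \ge\ |I|\big(|w_I|_{\hat g}-C|I|^\alpha\big).
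\]
So $\int_I|\dot\sigma-w_I|^2\le C|I|^{1+\alpha}$. In particular $|w_{I'}-w_I|\le C|I|^{\alpha/2}$ for $I'\subset I$ with $|I'|\ge|I|/2$.

On the whole interval, Jensen's inequality gives $|w_I|_{g_0}\ge3\theta/4$ for small $r_0$. By successive halving, all means lie within $Cr^{\alpha/2}$ of this one, so all subintervals are good. Campanato's criterion finishes the proof.
\end{proof}

\emph{From now on $g$ has timelike maximizers.} We will use the following observation. Let $\sigma$ be a unit speed timelike curve ending at $y$, with velocities in a compact subset of $TM$. Then there is $C$, depending only on this subset, such that for small $\delta$
\begin{equation}\label{corner}
\text{the point of $\sigma$ at proper time $C\delta$ before $y$ lies in $I^-(y')$ whenever $|y'-y|\le\delta$.}
\end{equation}
Indeed, the coordinate segment between these two points is timelike.

\begin{prop}\label{prop:tau}
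The function $\tau$ is continuous, and $\tau(x,y)>0$ if and only if $x\ll y$. On $\{\tau>0\}$ it is locally Lipschitz. The maximizers whose endpoints range over a compact subset of $\{\tau>0\}$, parametrized with constant speed, form a compact family in $C^1$.
\end{prop}

\begin{proof}
A maximizer of positive length is $C^1$ and timelike by Lemma~\ref{lem:short}. Applying \eqref{corner} at both ends shows that $\tau$ is lower semicontinuous.

A sequence of maximizers as in the statement subconverges uniformly to a maximizer of positive length. Cover the limit by short arcs satisfying the hypothesis of Lemma~\ref{lem:short} with $2\theta$ in place of $\theta$. By continuity of $\tau$, the corresponding arcs of the sequence eventually satisfy it with $\theta$. This gives compactness in $C^1$. The constant in \eqref{corner} is therefore locally uniform, which gives the Lipschitz bound.
\end{proof}

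\begin{defn}[Steep functions]
A locally Lipschitz function $u$ on an open set is \emph{steep} if $u(y)-u(x)\ge L(\sigma)$ for every causal curve $\sigma$ from $x$ to $y$ in that set. If equality holds, $\sigma$ is \emph{calibrated} by $u$.
\end{defn}

At a point where a steep function is differentiable, $du(w)\ge|w|_g$ for all future causal $w$. Hence $du$ is timelike and $|du|_g\ge1$. Equality holds if a calibrated $C^1$ timelike curve starts or ends at that point.

A closed set $P$ is \emph{future causally complete} (FCC) if $J^-(x)\cap P$ is compact for all $x$. In this case $\tau_P=\max_{z\in P}\tau(z,\cdot)$ is continuous on $J^+(P)$. By Proposition~\ref{prop:tau} it is steep on $I^+(P)$, with $|d\tau_P|_g=1$ a.e.

We require \eqref{ric} to hold in distributions for every smooth timelike vector field. In coordinates $\Ric=\partial\Gamma+\Gamma\Gamma$ with $\Gamma\in L^2_\loc$. By mollification, the inequality therefore extends to timelike fields $X$ and compactly supported test functions $\varphi\ge0$ of class $C^0\cap W^{1,2}$. Moreover
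\[
\int\varphi\,\Ric(X,X)=\int\dv(\varphi X)\dv X-\tr\big(\nabla(\varphi X)\circ\nabla X\big),
\]
since this holds for smooth data and both sides are continuous in $g,X,\varphi\in C^0\cap W^{1,2}$. If $\dv X$ is locally Lipschitz, an integration by parts gives the weak Bochner inequality
\begin{equation}\label{bochner}
\dv(\nabla_XX)\ \ge\ X(\dv X)+\tr(\nabla X\circ\nabla X)+m\kappa|X|_g^2 .
\end{equation}

\begin{defn}[Mean curvature in the support sense]\label{def:H}
We write $H_\Sigma\le\beta$ if for all $z\in\Sigma$ and $\eps>0$ there is a $C^1$ function $\phi$ near $z$ such that $-\nabla\phi$ is future timelike, $N_\phi$ is Lipschitz, and
\[
\phi(z)=0,\qquad\{\phi=0\}\subset J^+(\Sigma),\qquad\dv\nu_\phi\le\beta+\eps .
\]
\end{defn}

If $g$ is Lipschitz and $\phi\in C^{1,1}$, the condition on $N_\phi$ is automatic. So for smooth $g$ the definition includes the classical bound and the support bound of \cite{AGH98}. For Lipschitz $g$ it holds whenever $\Sigma$ is smooth and, for each $\eps$, the leaves of a flow-out of $\Sigma$ have mean curvature at most $\beta+\eps$ a.e.\ near $\Sigma$, as in \cite{CGH25}.

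\begin{defn}[Weak cosmological comparison condition]
We say that $(M,g,\Sigma)$ satisfies $CCC(\kappa,\beta)$ \emph{weakly} if \eqref{ric} holds in distributions and $\Sigma$ is a closed, connected, acausal, FCC topological hypersurface with $H_\Sigma\le\beta$.
\end{defn}

For an example with $\kappa=\beta=0$ and a metric that is not Lipschitz, take the product of $(\R,-dt^2)$ with a complete surface of nonnegative curvature that is smooth except near one point, where its metric is $e^{-2|x|^s}dx^2$, $0<s<1$. Let $\Sigma=\{t=0\}$ and $\phi=t$.

\section{Comparison results}\label{sec:comp}

From now on we assume \eqref{ric}. Let $\sn_\kappa$ be the solution of $f''+\kappa f=0$ with $f(0)=0$ and $f'(0)=1$, and put $\ct_\kappa=\sn_\kappa'/\sn_\kappa$. For any solution $f$ we write $F=mf'/f$, so that
\begin{equation}\label{riccati}
F'+F^2/m+m\kappa=0 .
\end{equation}

For $0<a<1$ put
\[
W(\xi)=-\frac{|\xi|_g^{1-a}}{1-a},\qquad X_v=-\partial_\xi W(dv)=N_v^a\,\nu_v .
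\]
Up to sign, $\dv X_v$ is the $p$-d'Alembertian with $p=1-a$. If $|dv|_g=1$, then $X_v=\nu_v=-\nabla v$ for every $a$. At a unit covector, in an adapted orthonormal frame, $\partial^2_\xi W=\operatorname{diag}(a,1,\dots,1)$. So $W$ is strictly convex on the timelike cone, and
\begin{equation}\label{diff}
\dv X_{v_1}-\dv X_{v_2}=-\dv\big(A\,d(v_1-v_2)\big),\qquad A=\int_0^1\partial_\xi^2W\big(t\,dv_1+(1-t)\,dv_2\big)\,dt .
\end{equation}
The matrix $A$ is uniformly elliptic as long as $dv_1,dv_2$ stay in a compact subset of that cone. We need one linear estimate. When it is applied in a chart, the volume density is absorbed into the coefficients.

\begin{lem}\label{lem:lin}
Let $R\ge3$, and let the eigenvalues of the symmetric matrix $A$ and the values of $\omega$ lie in $[\Lambda^{-1},\Lambda]$ on $B_R\subset\R^n$. Suppose that $w\in W^{1,2}(B_R)$ satisfies
\[
-\partial_i(A^{ij}\partial_jw)+\omega w\le\delta|dw|+q+\partial_iG^i
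\]
for nonnegative test functions in $W^{1,2}_0$ that vanish on $\{w\le0\}$. There are $\delta_0,\mu,C>0$, depending only on $n$ and $\Lambda$, such that for $\delta\le\delta_0$
\[
\operatorname*{ess\,sup}_{B_1}w\le C\big\|e^{-\mu|y|}(q_++|G|)\big\|_{L^\infty(B_R)}+Ce^{-\mu R}\|w\|_{L^2(B_R)} .
\]
\end{lem}

\begin{proof}
Test with $w_+\zeta^2e^{-4\mu|y|}$, where $\zeta$ is a cutoff equal to $1$ on $B_{R-1}$. For small $\mu$ and $\delta$, the terms coming from the weight and from $\delta|dw|$ are absorbed. This bounds $\|w_+\|_{L^2(B_2)}$ by the right-hand side. De Giorgi's local boundedness theorem \cite[Ch.~7]{Giu03}, which only tests with $\zeta^2(w-k)_+$ for $k\ge0$, gives the claim.
\end{proof}

In particular, suppose that $-\dv(A\,dw)+\lambda\omega w\le0$ on a fixed ball and that $\|w\|_{L^2}$ grows at most polynomially in $\lambda$. Rescaling by $\sqrt\lambda$ shows that
\begin{equation}\label{decay}
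w\le Ce^{-c\sqrt\lambda}\quad\text{near the center of the ball.}
\end{equation}

The next proposition replaces the Riccati comparison.

\begin{prop}[Resolvent of a steep function]\label{prop:res}
Let $U$ be open and relatively compact, and let $u$ be steep near $\overline U$. Let $f''+\kappa f=0$, let $J$ be a maximal open interval on which $f>0$, and put $\Omega=U\cap u^{-1}(J)$. Fix $a\in(0,1)$. There are functions $v_\lambda\in W^{1,2}(\Omega)$, $\lambda\ge1$, with the following properties. Put $s_\lambda=\lambda(u-v_\lambda)$, and for compact $K\subset U$ put $K_\lambda=\{x\in K\cap\Omega:f(u(x))\ge1/\lambda\}$.
\begin{enumerate}
\item For large $\lambda$, $v_\lambda$ is $C^1$ near $K_\lambda$, and $dv_\lambda$ stays there in a compact set of timelike covectors independent of $\lambda$. Moreover $|s_\lambda|\le C\sqrt\lambda\,f(u)$ and
\begin{equation}\label{res}
\dv X_{v_\lambda}=F(u)+s_\lambda/f(u)^2 .
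\end{equation}
\item As $\lambda\to\infty$, the right-hand side of \eqref{res} converges to $\dv X_u$ in distributions on $\Omega$.
\item If $u$ is differentiable at $z\in\Omega$, then $dv_\lambda(z+\lambda^{-1/2}y)\to du(z)$ locally uniformly in $y$.
\item If a curve in $K_\lambda$ from $z$ to $x$ is calibrated by $u$, then $s_\lambda(x)\le s_\lambda(z)+Ce^{-c\sqrt\lambda}$.
\end{enumerate}
\end{prop}

\begin{proof}
We abbreviate $f=f(u)$ and $F=F(u)$. On $\Omega$ we have $f\le C$, $|F|\le C/f$ and $|F'|\le C/f^2$.

\emph{Step 1: a uniformly elliptic problem.} Let $Y$ be the normalization of a smooth future timelike vector field. For some $\Lambda$, the differential $du$ takes values in
\[
\mathcal K=\{\xi\text{ timelike}:|\xi|_g\ge1,\ 0<\xi(Y)\le\Lambda\}.
\]
In orthonormal frames with first vector $Y$, this is a fixed compact convex subset of $\R^n$. Choose a smooth function $\widetilde W$ on $\R^n$, invariant under spatial rotations, that equals $W$ near $\mathcal K$ and has bounded, uniformly positive Hessian. (Cut off $W$, add a large multiple of the mollified squared distance to a slightly larger uniformly convex body, and average over rotations.) Put $\widetilde X_v=-\partial_\xi\widetilde W(dv)$. Then \eqref{diff} holds for $\widetilde X$ with $A$ uniformly elliptic.

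In a chart, $\widetilde X_v$ depends on $x$ only through a smooth function of $(x,g(x))$. By the H\"older gradient estimate for uniformly elliptic quasilinear equations \cite{GG84,Lie88}, and then by difference quotients,
\begin{equation}\label{reg}
v\in W^{1,2}_\loc,\quad\dv\widetilde X_v\in L^\infty_\loc\quad\Longrightarrow\quad v\in C^{1,\alpha'}_\loc\cap W^{2,2}_\loc
\end{equation}
for some $\alpha'>0$. The interior $C^{1,\alpha'}$ bound depends only on $\widetilde W$, on H\"older bounds for $g$ and $Y$, and on the suprema of $|v|$ and $|\dv\widetilde X_v|$.

Let $v=v_\lambda$ minimize
\[
\int_\Omega\widetilde W(dv)+Fe+\frac{\lambda e^2}{2f^2},\qquad e=u-v\in W^{1,2}_0(\Omega),\quad e/f\in L^2(\Omega).
\]
It solves \eqref{res} on $\Omega$ with $\widetilde X$ in place of $X$. Equivalently,
\begin{equation}\label{eeq}
-\dv(A\,de)+\lambda f^{-2}e=\dv X_u-F .
\end{equation}
Testing with $e$ gives
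\[
c\|de\|_2^2+\lambda\|e/f\|_2^2\le-\int X_u(e)-\int Fe .
\]
So the left-hand side is bounded, $e/f\to0$ in $L^2$, and $e\rightharpoonup0$ in $W^{1,2}$. The right-hand side then tends to $0$, so $dv_\lambda\to du$ in $L^2$. This proves (2).

\emph{Step 2: the bound on $s_\lambda$.} For $x\in K_\lambda$ put $r=f(u(x))$ and $\ell=r/\sqrt\lambda$. Since $f\circ u$ is Lipschitz, a coordinate ball of radius $cr$ about $x$ lies in $\Omega$, and $r/2\le f\le2r$ on it. Magnified by $1/\ell$, this ball has radius $R=c\sqrt\lambda$. On it, \eqref{eeq} is an equation for $\pm e/\ell$ of the form in Lemma~\ref{lem:lin}, with $q$ and $G$ bounded. The $L^2$ norm of $e/\ell$ is at most a power of $\lambda$, because $\ell\ge\lambda^{-3/2}$. Hence $|e|\le C\ell$ near $x$, which is the bound on $s_\lambda$.

This argument and the next one work for any $K$ and with any threshold $c/\lambda$ in place of $1/\lambda$. Their conclusions may therefore be used on the whole ball.

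\emph{Step 3: the modification of $W$ is not seen.} Let $\lambda_j\to\infty$ and $x_j\in K_{\lambda_j}$ with $x_j\to x_\infty$, and put
\[
u_j(y)=\frac{u(x_j+\ell_jy)-u(x_j)}{\ell_j},\qquad v_j(y)=\frac{v_{\lambda_j}(x_j+\ell_jy)-u(x_j)}{\ell_j}.
\]
By Step 2 and \eqref{reg}, along a subsequence $u_j\to u_\infty$ locally uniformly and $v_j\to v_\infty$ in $C^1_\loc(\R^n)$. The difference $u_\infty-v_\infty$ is bounded, and
\[
-\dv\partial_\xi\widetilde W(dv_\infty)+v_\infty=u_\infty
\]
for the constant metric $g(x_\infty)$.

Let $\mathcal C$ be a compact convex set containing $du_\infty$ a.e., and let $y_0\in\R^n$. The bounded function
\[
w=v_\infty(\cdot+y_0)-v_\infty-\max_{\xi\in\mathcal C}\xi(y_0)
\]
satisfies $-\dv(A\,dw)+w\le0$. Lemma~\ref{lem:lin} with $R\to\infty$ gives $w\le0$. Since $y_0$ is arbitrary, $dv_\infty\in\mathcal C$.

By convexity we may take $\mathcal C=\mathcal K$. So $\operatorname{dist}(dv_\lambda,\mathcal K)\to0$ uniformly on $K_\lambda$, which proves (1). Taking $x_j=z$ and $\mathcal C=\{du(z)\}$ proves (3).

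\emph{Step 4: the gradient estimate.} Write $N=N_v$, $\nu=\nu_v$, $\rho=N^a$ and $X=\rho\nu$. Let $\mathbf S=\nabla\nu|_{\nu^\perp}$, and let $\nabla^\perp$ be the part of the gradient orthogonal to $\nu$. By \eqref{reg}, $X\in C^0\cap W^{1,2}$. The Hessian of $v$ is symmetric a.e., so $\mathbf S$ is symmetric and $\nabla_\nu\nu=\nabla^\perp\log N$. Therefore
\begin{align*}
\nabla_XX&=\rho\big(\nu(\rho)\nu+a^{-1}\nabla^\perp\rho\big)=:\mathcal B\,d\rho,\\
\tr(\nabla X\circ\nabla X)&=\nu(\rho)^2+2a^{-1}|\nabla^\perp\rho|_g^2+\rho^2|\mathbf S|^2,
\end{align*}
where $\mathcal B$ is uniformly positive definite. Put $D=s_\lambda/f^2$. By \eqref{res}, $\dv X=F+D$ is locally Lipschitz, and $\rho\tr\mathbf S=F+D-\nu(\rho)$. Hence
\begin{align*}
\tr(\nabla X\circ\nabla X)&\ge\frac{F^2}m+\frac{2F}m\big(D-\nu(\rho)\big),\\
X(\dv X)&=\Big(F'-\frac{2F}mD\Big)X(u)+\frac\lambda{f^2}\big(X(u)-X(v)\big).
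\end{align*}
Inserting these in \eqref{bochner} and using \eqref{riccati} gives
\[
\dv(\mathcal B\,d\rho)\ge\frac\lambda{f^2}\big(X(u)-X(v)\big)+\Big(F'-\frac{2F}mD\Big)\big(X(u)-1\big)+m\kappa(\rho^2-1)-\frac{2F}m\nu(\rho).
\]
Steepness of $u$ gives $X(u)\ge\rho$. Where $\rho>1$ we also have $X(v)=N^{a-1}\le1$, so $X(u)-X(v)\ge X(u)-1\ge\rho-1$. By Step 2, $|F'-2FD/m|\le C\sqrt\lambda/f^2$. For large $\lambda$ the first term thus absorbs the second and third, and
\[
\dv(\mathcal B\,d\rho)\ge\frac\lambda{2f^2}(\rho-1)-\frac Cf|d\rho|
\]
for test functions vanishing on $\{\rho\le1\}$. On the magnified ball, Lemma~\ref{lem:lin} applies to the bounded function $\rho-1$, with $\delta=C/\sqrt\lambda$ and $q=G=0$. We obtain
\[
|dv_\lambda|_g\ge1-Ce^{-c\sqrt\lambda}\quad\text{on }K_\lambda .
\]
Along a calibrated curve $\sigma$ in $K_\lambda$, the function $u$ increases by $L(\sigma)$, while $v_\lambda$ increases by at least $(1-Ce^{-c\sqrt\lambda})L(\sigma)$. Multiplying the difference by $\lambda$ proves (4).
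\end{proof}

For Lipschitz metrics and $P$ a point, the following is proved in \cite{BS26} by optimal transport.

\begin{thm}[d'Alembert comparison]\label{thm:point}
Let $P$ be closed and FCC, for instance a point, and let $u=\tau_P$. Then $\dv\nu_u\le m\ct_\kappa(u)$ on $I^+(P)$ if $\kappa\le0$, and on $\{0<u<\pi/\sqrt\kappa\}$ if $\kappa>0$.
\end{thm}

\begin{proof}
Let $K'$ be a compact subset of this region, and let $0<u_0<\min_{K'}u$. The maximizers from $P$ to $K'$, restricted to $\{u\ge u_0\}$, lie in a compact set $K\subset I^+(P)$. Apply Proposition~\ref{prop:res} near $K$ with $f(t)=\sn_\kappa(t-u_0)$.

On a maximizer ending at $x\in K'$, let $z$ be the first point with $u>u_0$ and $f(u)=1/\lambda$. For large $\lambda$ the arc from $z$ to $x$ lies in $K_\lambda$. By (1) and (4),
\[
s_\lambda(x)\le C\lambda^{-1/2}+Ce^{-c\sqrt\lambda}.
\]
By (2), $\dv\nu_u\le m\ct_\kappa(u-u_0)$ in the interior of $K'$. Let $u_0\to0$.
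\end{proof}

From now on $f$ and $b$ are as in \eqref{model}, so that $F(0)=\beta$.

\begin{thm}[Mean curvature comparison]\label{thm:mc}
Let $\kappa,\beta\in\R$, let $(M,g,\Sigma)$ satisfy $CCC(\kappa,\beta)$ weakly, and put $u=\tau_\Sigma$. Then $\dv\nu_u\le F(u)$ on $\{0<u<b\}$.
\end{thm}

\begin{proof}
Let $U\Subset\{0<u<b\}$ be open, and let $v_\lambda,s_\lambda$ be given by Proposition~\ref{prop:res}. They depend on $a$. We claim that for all $x\in U$ and $\eps>0$,
\begin{equation}\label{claim}
\limsup_{\lambda\to\infty}s_\lambda(x)\le(2n+3)\eps\qquad\text{if }a\le a_0(x,\eps).
\end{equation}

This implies the theorem. Indeed, $b<\pi/\sqrt\kappa$ if $\kappa>0$, so Theorem~\ref{thm:point} gives $\dv\nu_u\le F(u)+\Lambda/f(u)^2$ on $U$, with $\Lambda$ independent of $a$. By \eqref{eeq}, estimate \eqref{decay} applies to $s_\lambda-\Lambda$. Hence $s_\lambda\le\Lambda+o(1)$ locally uniformly. For a test function $\chi\ge0$ on $U$, Proposition~\ref{prop:res}(2) and Fatou's lemma give
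\[
\langle\dv\nu_u-F(u),\chi\rangle\le\int\chi f(u)^{-2}\limsup_\lambda s_\lambda .
\]
Now let $a\to0$ and use Fatou's lemma again. (Both limits are taken along sequences.)

It remains to prove \eqref{claim}. Let $\sigma$ be a maximizer from $\Sigma$ to $x$, starting at $z$. Let $\phi$ be as in Definition~\ref{def:H}, scaled so that $N_\phi(z)=1$. Choose coordinates centered at $z$ in which $g(z)$ is the Minkowski metric and $d\phi(z)=dy^0$.

\emph{Step 1: a lower support function.} Near $z$, the function $\phi$ increases along causal curves at a rate comparable to their Euclidean speed. The length of such a curve is at most $\int N_\phi\,d\phi$, with equality for integral curves of $\nu_\phi$, which exist by Peano's theorem. Since $N_\phi$ is Lipschitz and $\{\phi=0\}\subset J^+(\Sigma)$, for $y,y'$ near $z$ we get
\begin{equation}\label{lapse}
\begin{aligned}
\tau(y,y')&\le\big(1+C|y|+C|y'|\big)\big(\phi(y')-\phi(y)\big)&&\text{if }y\le y',\\
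u(y)&\ge(1-C|y|)\,\phi(y)&&\text{if }\phi(y)\ge0 .
\end{aligned}
\end{equation}
Put $\psi=\phi-k\phi^2$, where $k=k(\eps)$ is so large that $C|y||\phi|\le\frac\eps4|y|^2+k\phi^2$ for the constants $C$ below. Let $B$ be a small closed ball about $z$. For $y\in B$ and $y\le y'$ we have
\begin{equation}\label{two}
\psi(y)-\tfrac\eps2|y|^2+\tau(y,y')\le
\begin{cases}
u(y')&\text{for $y'$ near }\sigma\setminus\{z\},\\
\phi(y')+C_\eps|y'|^2&\text{for $y'$ near }z .
\end{cases}
\end{equation}
The second case follows from \eqref{lapse} and Young's inequality. In the first case, if $\phi(y)\ge0$ then $\psi(y)-\frac\eps2|y|^2\le u(y)$, and the reverse triangle inequality applies. If $\phi(y)<0$, a maximizer from $y$ to $y'$ crosses $\{\phi=0\}$ at a point $y''$ with $|y''|\le C|y|$, because near $z$ the set $\{\phi\le0\}$ meets $J^+(z)$ only in $z$. Then $\tau(y,y'')\le(1+C|y|)|\phi(y)|$ and $\tau(y'',y')\le u(y')$, which gives \eqref{two}.

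With $\psi_\eps=\psi-\eps|y|^2$, define near $\sigma$
\[
\tilde u(y')=\max\{\psi_\eps(y)+\tau(y,y'):y\in B,\ y\le y'\}.
\]
Near $\sigma\setminus\{z\}$ we have $\tau(z,\cdot)\le\tilde u\le u$, with equality on $\sigma$. By \eqref{two}, a maximizing $y$ tends to $z$ when $y'$ tends to a point of $\sigma\setminus\{z\}$. So $\tilde u$ is locally Lipschitz there by Proposition~\ref{prop:tau}.

Near $z$ we have $\psi_\eps\le\tilde u\le\phi+C_\eps|\cdot|^2$. Thus $\tilde u(z)=0$ and $d\tilde u(z)=dy^0$, and a maximizing $y$ satisfies $|y|\le C_\eps|y'|$. Moreover
\[
\tau(y,y')\ge\psi_\eps(y')-\psi_\eps(y)\ge\tfrac12(y'^0-y^0),
\]
so Lemma~\ref{lem:short} applies to a maximizer from $y$ to $y'$. Let $|y''-y'|=\delta$. If $\tau(y,y')\ge C\delta$, then \eqref{corner} gives $\tilde u(y'')\ge\tilde u(y')-C\delta$. Otherwise $|y-y'|\le C\delta$, and the same bound follows from $\tilde u(y'')\ge\psi_\eps(y'')$.

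Hence $\tilde u$ is Lipschitz near $\sigma$. It is steep, and it calibrates $\sigma$. Let $\tilde v_\lambda,\tilde s_\lambda$ be given by Proposition~\ref{prop:res} for $\tilde u$ on a neighborhood of $\sigma$.

\emph{Step 2: the initial value.} The function $N_\psi$ is Lipschitz, $N_\psi(z)=1$, and $\nu_\psi=\nu_\phi$. So for all sufficiently small $a$,
\[
\dv X_\psi=N_\psi^a\big(\dv\nu_\phi+a\,\nu_\phi(\log N_\psi)\big)\le\beta+2\eps\quad\text{near }z .
\]
Put $Z(y)=\lambda(\psi-\tilde v_\lambda)(\lambda^{-1/2}y)$. Use \eqref{diff} and \eqref{res}, together with $\tilde u\ge\psi_\eps$ and $F(\tilde u)\ge\beta-\eps$ near $z$. On a ball of radius $c\sqrt\lambda$ this gives
\[
-\dv(A\,dZ)+\omega Z\le3\eps+\eps\omega|y|^2,\qquad\omega=f(\tilde u)^{-2}.
\]
As $\lambda\to\infty$, $\omega$ and the volume density tend to $1$ locally uniformly. By Proposition~\ref{prop:res}(3), also $A\to A_0=\operatorname{diag}(a,1,\dots,1)$ locally uniformly.

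The function $Q=\eps(2n+3+|y|^2)$ satisfies $-\partial_i(A_0^{ij}\partial_jQ)+Q\ge3\eps+\eps|y|^2$. So $Z-Q$ satisfies the inequality of Lemma~\ref{lem:lin}, with $q_+$ and $G$ that are $O(1+|y|^2)$ and tend to $0$ locally uniformly. Hence
\[
\limsup\tilde s_\lambda(z)=\limsup Z(0)\le(2n+3)\eps .
\]
By Proposition~\ref{prop:res}(4), the same bound holds for $\limsup\tilde s_\lambda(x)$.

\emph{Step 3: from $\tilde u$ to $u$.} Near $x$ we have $\tilde u\le u$. For $w=\tilde v_\lambda-v_\lambda$ and large $\lambda$, \eqref{diff} and \eqref{res} give
\begin{align*}
-\dv(A\,dw)+\frac{\lambda w}{f(u)^2}
&=F(\tilde u)-F(u)+\tilde s_\lambda\Big(\frac1{f(\tilde u)^2}-\frac1{f(u)^2}\Big)-\frac{\lambda(u-\tilde u)}{f(u)^2}\\
&\le(C\sqrt\lambda-c\lambda)(u-\tilde u)\le0 .
\end{align*}
By \eqref{decay}, and since $u(x)=\tilde u(x)$,
\[
s_\lambda(x)=\tilde s_\lambda(x)+\lambda w(x)\le\tilde s_\lambda(x)+o(1).
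\]
This proves \eqref{claim}.
\end{proof}

\begin{cor}[Hawking's bound]\label{cor:hawking}
Under the same assumptions, $\tau_\Sigma<b$ on $I^+(\Sigma)$.
\end{cor}

\begin{proof}
Otherwise $b<\infty$ and $u(x)=b$ for some $x$. Let $\chi\ge0$ be a test function supported near $x$, with $\chi(x)>0$. Let $0\le\eta\le1$ be smooth and nonincreasing and vanish near $[b,\infty)$. Testing Theorem~\ref{thm:mc} with $\chi\eta(u)$ gives $\int\chi\eta(u)F(u)\ge-\int|\nu_u(\chi)|$. Since $F(t)\le-c/(b-t)$ for $t<b$ close to $b$, it follows that
\[
\int_{\{u<b\}}\frac{\chi}{b-u}<\infty .
\]
But $u$ is Lipschitz and crosses the value $b$ on every timelike coordinate line near $x$. So the integral diverges by Fubini's theorem.
\end{proof}

\section{Equality in the mean curvature comparison}\label{sec:eq}

If equality holds on an open set, we obtain a local warped product. The normal field is a priori only H\"older continuous, so its flow requires an argument.

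\begin{thm}[Local rigidity]\label{thm:local}
Let $u$ be steep on an open set $E$, with $|du|_g=1$ a.e., $f(u)>0$ and $\dv\nu_u=F(u)$. Then $u\in C^1$, and $\nu=\nu_u$ has unique integral curves and a $C^1$ local flow $\Phi$. Let $S$ be a component of $\{u=t_0\}$, and put $h=f(t_0)^{-2}g|_S$. Then $\Psi(t,p)=\Phi_{t-t_0}(p)$ is an open $C^1$ embedding of its domain, and
\[
\Psi^*g=-dt^2+f(t)^2h .
\]
\end{thm}

\begin{proof}
Locally $X_u=\widetilde X_u$, so $u\in C^{1,\alpha'}_\loc\cap W^{2,2}_\loc$ by \eqref{reg}. Since $\nabla_\nu\nu=0$ and $\tr\mathbf S=F(u)$, \eqref{bochner} and \eqref{riccati} give
\[
0\ge F'(u)+|\mathbf S|^2+m\kappa=\Big|\mathbf S-\frac{f'(u)}{f(u)}\,\mathrm{id}\Big|^2 .
\]
So $\mathcal L_\nu g=2(f'/f)(g+du^2)$ and $\mathcal L_\nu du=0$ a.e. Hence the Riemannian metric
\[
\tilde g=du^2+f(u)^{-2}(g+du^2)\in C^{0,\alpha'}_\loc\cap W^{1,2}_\loc
\]
satisfies $\mathcal L_\nu\tilde g=0$. Thus $\nu$ is divergence free for $\tilde g$, and for $w_1,w_2\in C^1\cap W^{2,2}$,
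\begin{equation}\label{killing}
\nu\langle dw_1,dw_2\rangle_{\tilde g}=\langle d(\nu w_1),dw_2\rangle_{\tilde g}+\langle dw_1,d(\nu w_2)\rangle_{\tilde g}\quad\text{a.e.}
\end{equation}

A H\"older Riemannian metric has local harmonic coordinates $(w^i)$ of class $C^1$, and all its weakly harmonic functions are $C^1$ \cite{Tay06}. Here $w^i\in W^{2,2}_\loc$ by difference quotients. Integrate \eqref{killing} against the volume of $\tilde g$, with $w_1=w^i$ and $w_2$ a test function. The left-hand side and the last term integrate to zero. So $\nu w^i$ is weakly harmonic, and hence $C^1$.

Thus $\nu$ is a $C^1$ vector field in the chart $(w^i)$. This gives uniqueness and the $C^1$ flow. Let $\mathcal G=(\langle dw^i,dw^j\rangle_{\tilde g})$. In this chart \eqref{killing} reads
\[
\nu(\mathcal G)=D\nu\,\mathcal G+\mathcal G\,D\nu^{\top}.
\]
The right-hand side is continuous, so this equation holds along every flow line. Comparing with the variational equation for $D\Phi_t$ shows that $\Phi_t$ preserves $\tilde g$. Since also $u\circ\Phi_t=u+t$, the formula for $\Psi^*g$ follows. Uniqueness of integral curves makes $\Psi$ injective.
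\end{proof}

\section{A splitting theorem for hypersurfaces with a maximal ray}\label{sec:ray}

In this section $(M,g,\Sigma)$ satisfies $CCC(\kappa,\beta)$ weakly, \eqref{range} holds, and $u=\tau_\Sigma$. Either $b<\infty$ and $f(t)=\sn_\kappa(b-t)/\sn_\kappa(b)$, or $b=\infty$, $\kappa\le0$ and $f(t)=e^{-\sqrt{|\kappa|}t}$. In both cases
\begin{equation}\label{limit}
F(t)=-m\lim_{T\to b}\ct_\kappa(T-t)\qquad\text{and}\qquad\int^b\frac{dt}{f(t)}=\infty .
\end{equation}

\begin{defn}[Maximal rays and generators]
A \emph{$\Sigma$-ray of length $b$} is a unit speed timelike curve $\gamma:[0,b)\to M$ with $\gamma(0)\in\Sigma$ and $u(\gamma(t))=t$. Its \emph{Busemann function} on $\mathcal D=I^+(\Sigma)\cap I^-(\gamma)$ is the decreasing limit
\[
u^+=\lim_{T\to b}u^+_T,\qquad u_T^+(x)=T-\tau(x,\gamma(T)).
\]
A \emph{generator} is a unit speed timelike curve $\sigma$ in $\mathcal D$, defined on an open interval, with $u(\sigma(t))=u^+(\sigma(t))=t$. We write $E$ for the union of all generators.
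\end{defn}

Generators correspond to the adapted curves of \cite{BGM25}. They are maximizers, and $\gamma|_{(0,b)}$ is one of them. By Corollary~\ref{cor:hawking}, $\gamma$ is future inextendible, so it eventually leaves every compact set. The reverse triangle inequality gives, on $\mathcal D$ and for $T$ close to $b$,
\begin{equation}\label{order}
u\le u^+\le u_T^+<b,\qquad w(y)\ge w(x)+\tau(x,y)\quad\text{for }x\le y,\ w\in\{u,u^+\}.
\end{equation}

\begin{lem}[Properties of the Busemann function]\label{lem:bus}
Each $x_0\in E$ has a neighborhood $V$ on which $u^+$ is steep, $|du^+|_g=1$ a.e., and $\dv\nu_{u^+}\ge F(u^+)$. At every $x\in V$ there starts a future inextendible timelike curve in $\mathcal D$ along which $u^+$ increases at unit rate.
\end{lem}

\begin{proof}
Let $x_0=\sigma(t_0)$ for a generator $\sigma$, and let $x_-=\sigma(t_0-\eps)$. Choose a small closed coordinate ball $B\subset\mathcal D\cap I^+(x_-)$ about $x_0$. We claim that there is $\theta>0$ with the following property: for $x$ near $x_0$ and $T$ near $b$, every maximizer from $x$ to $\gamma(T)$ first meets $\partial B$ at a point $y$ with $\tau(x,y)\ge\theta$.

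If not, there are $x_j\to x_0$, $T_j\to b$ and such points $y_j\to y\in\partial B$ with $\tau(x_j,y_j)\to0$. Then $x_0\le y$ and $\tau(x_0,y)=0$. Since $u_T^+$ is continuous and decreasing in $T$, we have $\limsup u^+_{T_j}(x_j)\le t_0$. On the other hand,
\[
u^+_{T_j}(x_j)+\tau(x_j,y_j)=u^+_{T_j}(y_j)\ge u(y_j)\ge t_0-\eps+\tau(x_-,y_j).
\]
So $\tau(x_-,y)\le\eps$. The arc of $\sigma$ from $x_-$ to $x_0$, followed by a null curve to $y$, is then a maximizer of positive length that is not timelike. This contradiction proves the claim.

By the claim and Proposition~\ref{prop:tau}, the functions $u_T^+$ are uniformly Lipschitz on a neighborhood $V$ of $x_0$. So they converge uniformly there, and $u^+$ is steep.

For $x\in V$, maximizers from $x$ to $\gamma(T_j)$, $T_j\to b$, subconverge to a future inextendible maximizing curve $\sigma_x$. It has positive length by the claim, so it is timelike. Let $y'$ precede $y$ on $\sigma_x$, and let $y_j\to y$ lie on the approximating maximizers. Then $y'\ll y_j$ for large $j$. So $y'\in\mathcal D$, and
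\[
u^+(y')\le u^+_{T_j}(y_j)-\tau(y',y_j)=u^+_{T_j}(x)+\tau(x,y_j)-\tau(y',y_j)\longrightarrow u^+(x)+\tau(x,y').
\]
By \eqref{order}, equality holds in the limit. This gives the required curve, and also $|du^+|_g=1$ a.e.

Finally, Theorem~\ref{thm:point} with the time orientation reversed gives
\[
\dv(-\nabla u_T^+)\ge-m\ct_\kappa(T-u_T^+)\quad\text{on }V.
\]
(For $\kappa>0$ note that $T-u_T^+<b<\pi/\sqrt\kappa$.) The left-hand side is linear in $u_T^+$, so we may let $T\to b$ and use \eqref{limit}.
\end{proof}

\begin{prop}\label{prop:open}
The set $E$ is open, and $\dv\nu_u=F(u)$ on $E$. Each point of $E$ lies on a generator that issues from $\Sigma$ and is future inextendible.
\end{prop}

\begin{proof}
Let $x_0\in E$. The function $w=u^+-u$ is nonnegative and vanishes at $x_0$. By Lemma~\ref{lem:bus}, Theorem~\ref{thm:mc} and \eqref{diff}, near $x_0$
\[
-\dv(A\,dw)\ge F(u^+)-F(u)\ge-Cw .
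\]
The strong maximum principle for weak supersolutions \cite[Thm.~8.19]{GT01} gives $w=0$ near $x_0$. Both comparison inequalities are then equalities.

For $x$ near $x_0$, concatenate a maximizer from $\Sigma$ to $x$ with the curve of Lemma~\ref{lem:bus}. By \eqref{order}, $u$ and $u^+$ agree along the concatenation and increase at unit rate. It is therefore a maximizer, hence $C^1$, and it is a generator.
\end{proof}

Theorem~\ref{thm:local} now applies on $E$. Along a generator $du(\dot\sigma)=1=|\dot\sigma|_g$, so $\dot\sigma=\nu$. The generators of Proposition~\ref{prop:open} are thus exactly the maximal flow lines of $\nu$. Fix $t_0\in(0,b)$, let $S$ be the component of $E\cap\{u=t_0\}$ containing $\gamma(t_0)$, and let $h,\Psi$ be as in Theorem~\ref{thm:local}. We still have to show that the flow lines have full length. As in \cite{Gal89b}, this uses global hyperbolicity.

\begin{prop}\label{prop:complete}
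The map $\Psi$ is defined on all of $(0,b)\times S$, and $(S,h)$ is a complete metric space.
\end{prop}

\begin{proof}
Use the conformal time $\eta=\int_{t_0}^tdt/f$ in place of $t$. By \eqref{limit}, it runs through $[0,\infty)$ as $t$ runs through $[t_0,b)$. Let $p(s)$, $0\le s\le s_1$, be a $C^1$ path in $S$ of speed at most one, with $p(0)=\gamma(t_0)$. Let $\eta^*(s)\in(0,\infty]$ be the conformal time at which the flow line through $p(s)$ ends. This function is lower semicontinuous, and $\eta^*(0)=\infty$.

Suppose $\eta^*(s_1)<\infty$. Choose $R>\eta^*(s_1)+s_1$, and let $s'>0$ be the least $s$ with $\eta^*(s)\le R-s$. For $0\le\eta<\eta^*(s')$, consider the curve
\[
s\mapsto\Psi\big(\eta+s'-s,\,p(s)\big),\qquad s\text{ decreasing from $s'$ to $0$}.
\]
It is well defined by the choice of $s'$, it is causal, and it ends on $\gamma$ before conformal time $R$. So the future inextendible flow line from $p(s')$ stays in a compact causal diamond. This is impossible, and the first assertion follows.

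Let $(p_j)$ be a Cauchy sequence in $S$. Given $t\in(0,b)$ and small $\eps>0$, for all large $i,j$ we have
\[
\Psi(t-\eps,p_i)\le\Psi(t,p_j)\le\Psi(t+\eps,p_i).
\]
By global hyperbolicity and Proposition~\ref{prop:tau}, the curves $\Psi(\cdot,p_j)$ subconverge to a unit speed maximizer $\sigma$ on $(0,b)$. The displayed relations pass to the limit $j\to\infty$. They show that $\sigma(t)\in\mathcal D$ and, by \eqref{order}, that
\[
t-\eps\le u(\sigma(t))\le u^+(\sigma(t))\le t+\eps .
\]
So $\sigma$ is a generator. Hence $\sigma(t_0)$ lies in $S$ and is the limit of $(p_j)$.
\end{proof}

\begin{thm}[Maximal ray splitting]\label{thm:main}
Let $g\in C^{0,\alpha}_\loc\cap W^{1,2}_\loc$ be globally hyperbolic with timelike maximizers. Let $(M,g,\Sigma)$ satisfy $CCC(\kappa,\beta)$ weakly, with $\kappa>0$ or $\beta\le-(n-1)\sqrt{|\kappa|}$, and suppose there is a $\Sigma$-ray of length $b$. Then there are a complete $C^1$ manifold $(S,h)$ with continuous Riemannian metric and a $C^1$ isometry
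\[
\Psi:\big((0,b)\times S,\ -dt^2+f(t)^2h\big)\longrightarrow(I^+(\Sigma),g),\qquad\tau_\Sigma(\Psi(t,p))=t .
\]
Moreover, $\Sigma$ is a spacelike $C^1$ hypersurface, $\Psi$ extends continuously to $t=0$, and $\Psi(0,\cdot)$ is a distance preserving bijection from $(S,h)$ onto $(\Sigma,g|_\Sigma)$.
\end{thm}

\begin{proof}
The image $E_0$ of $\Psi$ is open, and $I^+(\Sigma)$ is connected because $\Sigma$ is. If $E_0\ne I^+(\Sigma)$, there is a smooth path $\sigma:[0,1]\to I^+(\Sigma)$ with $\sigma([0,1))\subset E_0$ and $\sigma(1)\notin E_0$. The function $u\circ\sigma$ is Lipschitz, and by Corollary~\ref{cor:hawking} its values lie in a compact subset of $(0,b)$. The projection of $\sigma$ to $S$ has squared speed
\[
f(u)^{-2}\big(g(\dot\sigma,\dot\sigma)+du(\dot\sigma)^2\big),
\]
which is bounded. By completeness of $S$, the path converges in $E_0$, a contradiction. So $\Psi$ is onto.

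Each flow line has a past endpoint on $\Sigma$. By FCC and Proposition~\ref{prop:tau}, the flow lines depend continuously on $p$ in the $C^1$ topology up to $t=0$. Conversely, let $z\in\Sigma$ and suppose $\Psi(t_j,p_j)\to z$, with $t_j\ge0$. If $z\ll y=\Psi(t,p)$, then $\Psi(t_j,p_j)\ll y$ for large $j$, so $d_h(p_j,p)\le\int_0^tds/f(s)$. Letting $y\to z$ shows that $(p_j)$ is a Cauchy sequence whose limit depends only on $z$. Hence $\Psi$ extends to a homeomorphism $[0,b)\times S\to\Sigma\cup I^+(\Sigma)$, and $\nu$ extends continuously to $\Sigma$.

In a chart about a point of $\Sigma$ with timelike $\partial_0$, both $\Sigma$ and the level sets $\{u=t\}$ are graphs. Since $du$ extends continuously to $\Sigma$, these graphs converge to $\Sigma$ in $C^1$ as $t\to0$. So $\Sigma$ is $C^1$ and spacelike, and the induced metrics converge uniformly to $g|_\Sigma$. Each $\Psi(t,\cdot)$ is an isometry from $(S,f(t)^2h)$ onto $\{u=t\}$, and $f(0)=1$. Therefore the homeomorphism $\Psi(0,\cdot)$ preserves distances locally. It then preserves lengths, and hence all distances.
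\end{proof}

\begin{rem}
If $g$ and $\Sigma$ are smooth, the flow lines are the geodesics normal to $\Sigma$. Then $\Psi$ is the normal exponential map, and we recover Graf's theorem.
\end{rem}

\section{A splitting theorem for timelike lines}\label{sec:line}

The arguments of Section~\ref{sec:ray} also apply when $\tau_\Sigma$ is replaced by a past Busemann function.

\begin{thm}[Splitting along a line]\label{thm:line}
Let $g\in C^{0,\alpha}_\loc\cap W^{1,2}_\loc$ be globally hyperbolic with timelike maximizers, and let \eqref{ric} hold in distributions with $\kappa=0$. Suppose there is a unit speed maximizing timelike curve $\gamma:\R\to M$. Then $(M,g)$ is $C^1$-isometric to $(\R\times S,-dt^2+h)$, where $(S,h)$ is a complete $C^1$ manifold with continuous Riemannian metric.
\end{thm}

\begin{proof}
Put $f=1$, $b=\infty$ and $\mathcal D=I^+(\gamma)\cap I^-(\gamma)$. Define $u^+$ as before, and let
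\[
u(x)=\lim_{T\to\infty}\big(\tau(\gamma(-T),x)-T\big).
\]
Then \eqref{order} holds, and $\gamma$ is a generator. The proof of Lemma~\ref{lem:bus} used no other property of $u$. So the lemma applies to $u^+$ and, after reversing time, to $-u$.

Near $E$ this gives $\dv\nu_u\le0$, and past inextendible curves along which $u$ changes at unit rate. These replace Theorem~\ref{thm:mc} and the maximizers from $\Sigma$ in the proof of Proposition~\ref{prop:open}. Hence $E$ is open, Theorem~\ref{thm:local} applies, and the flow lines are inextendible in both directions. The proof of Proposition~\ref{prop:complete}, with its first part applied in both time directions, shows that $\Psi$ is an isometry from $\R\times S$ onto an open set $E_0$, with $S$ complete.

Suppose $x\in\partial E_0$, and choose $y\gg x$. If $y\in E_0$, use the pair $x,y$. Otherwise use $x',y$, where $x'\in E_0$ is close to $x$. In either case we get two chronologically related points of which exactly one lies in $E_0$.

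Follow a unit speed maximizer between them, starting from the point in $E_0$, until it first leaves $E_0$. This arc $(t(s),p(s))$ is maximizing in the product. Hence $\dot t$ is constant, since otherwise making $t$ an affine function of the arclength of $p$ would increase the length of some subarc. So $|\dot t|$ and $|\dot p|_h$ are bounded, and the arc converges in $\R\times S$. This is a contradiction. Thus $E_0$ has no boundary, and $E_0=M$.
\end{proof}

By Lemma~\ref{lem:time}, Theorems~\ref{thm:main} and~\ref{thm:line} hold with no assumption on maximizers under hypothesis (b) of the introduction, and in particular for every locally Lipschitz metric.

\end{document}
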